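\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thma}{Theorem A}

\title{Wrapping probabilities of critical percolation on the torus\\ via conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1994 Pinson predicted the scaling limit of the probability that a critical percolation
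cluster wraps around a torus in a given homology class. We prove his formula for site
percolation on the triangular lattice, for every modulus and every class. We also obtain the
law of the number of wrapping clusters, and an analogous law on the Klein bottle. The proof
conformally welds the annulus between a circle and a percolation loop to itself. This produces
a torus with a random modulus, and the density of the modulus is the partition function of the
wrapping interface times an explicit infinite product. The same density can be computed from
the conformal radii of $\mathrm{CLE}_6$, and comparing the two expressions gives the formula.
\end{abstract}

\section{Introduction}

When Langlands, Pouliot and Saint-Aubin~\cite{LPS94} tested the conformal invariance of
critical percolation, they ran simulations on simply connected domains, on annuli, and on closed
surfaces. Conformal field theory has supplied exact predictions in all three geometries: those of
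Cardy for the rectangle~\cite{Car92} and the annulus~\cite{Car02}, and that of
Pinson~\cite{Pin94} for the torus. On the triangular lattice the first was proved by
Smirnov~\cite{Smi01} and the second by Sun, Xu and Zhuang~\cite{SXZ24}.

Pinson's formula rests on the Coulomb gas description of Di Francesco, Saleur and
Zuber~\cite{DSZ87}. It is a standard input in numerical determinations of percolation
thresholds~\cite{NZ01}, but we are not aware of an earlier proof. Results of this kind are known
for dimers~\cite{BdT09,Dub15}, where determinants are available. For percolation there are two
obstacles. A torus has no boundary from which to start an exploration. Its modulus also has two
real parameters, whereas the method used for the annulus~\cite{ARS22,SXZ24}, and its recent
extension to the disk with two marked points~\cite{CJSW26}, invert a transform in one real
variable.

Our starting point is a principle of Sun and Yu~\cite{SY23}. They conformally weld Liouville
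quantum gravity surfaces into a marked disk whose conformal modulus is random. They show that the
density of this modulus is the partition function of the SLE interfaces, multiplied by a factor
which does not involve the interfaces. Thus a partition function is determined as soon as the law
of the modulus can be found by other means.

In this paper we prove an analogue of this principle on the torus. We weld along harmonic measure instead of
quantum length, because the modulus is then the derivative of a conformal map whose law is known.
Theorem~\ref{thm:weld} is the resulting welding identity. From it we deduce Pinson's formula
(Theorem~\ref{thm:main}) and a formula for the Klein bottle (Theorem~\ref{thm:klein}).

Sections~\ref{sec:intro-perc} and~\ref{sec:intro-weld} introduce the model and the welding.
The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:future} lists open
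questions. Section~\ref{sec:pre} collects what we need about the scaling limit. The proofs are in
Sections~\ref{sec:weld} and~\ref{sec:wrap}.

\subsection{Critical percolation on the torus}\label{sec:intro-perc}

Fix $\tau$ with $\im\tau>0$ and let $\Lambda=\Z+\tau\Z$. Consider triangular lattices
$L_n=\delta_n(\Z+e^{i\pi/3}\Z)$, with $\delta_n\in\C^*$ and $\delta_n\to0$, such that $L_n$
contains $1$ and a point $\tau_n$, where $\tau_n\to\tau$. Such sequences exist for every $\tau$.
The hexagons dual to $L_n$ tile the torus $\C/(\Z+\tau_n\Z)$, whose first homology group we
identify with $\Lambda$. Color the hexagons black or white, independently and with equal
probability. The \emph{interfaces} are the simple loops separating the two colors, oriented with
black on the left.

Let $H_n\subset\Lambda$ be the subgroup generated by the classes of black circuits. There are two
possibilities.
\begin{itemize}
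\item All interfaces are contractible. Then one cluster carries the whole homology, and $H_n$ is
$\Lambda$ or $\{0\}$ according to its color.
\item The non-contractible interfaces have classes $\pm\omega$ for a primitive $\omega\in\Lambda$.
They alternate in orientation and cut the torus into annuli. Each annulus contains one wrapping
cluster, and these are alternately black and white. Then $H_n=\Z\omega$.
\end{itemize}
For primitive $\omega$, let $J_n(\omega)$ be the number of interfaces of class $+\omega$. It is
the number of black wrapping clusters when $H_n=\Z\omega$, and it is zero otherwise.

\subsection{Percolation loops and conformal welding}\label{sec:intro-weld}

Let $\X$ be the space of oriented loops in $\C^*$ with winding number one around $0$, with the
uniform distance modulo reparameterization. The loops need not be simple. For $\gamma\in\X$, let
$D_\gamma$ be the component of $\C\setminus\gamma$ containing $0$. Let $f_\gamma:\D\to D_\gamma$
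be the conformal map from the unit disk with $f_\gamma(0)=0$ and $f_\gamma'(0)>0$, and put
$\CR(\gamma)=f_\gamma'(0)$. We use the same notation for loops of winding number $-1$.

Camia and Newman~\cite{CN06} proved that percolation interfaces have a scaling limit, both in the
plane and in Jordan domains with monochromatic boundary condition. In a domain the limit is the
nested conformal loop ensemble $\mathrm{CLE}_6$~\cite{She09}. The exact computation that we use is
due to Schramm, Sheffield and Wilson.

\begin{thma}[\cite{SSW09}]
Let $\gamma_1,\gamma_2,\dots$ be the loops of a nested $\mathrm{CLE}_6$ in $\D$ which surround
$0$, listed from the outside in. Then $(-\log\CR(\gamma_j))_{j\ge1}$ is a random walk started
from $0$, whose step $B$ satisfies
\[
\E[e^{-sB}]=\frac1{2\cosh\big(\frac{2\pi}{\sqrt3}\sqrt{s-1/12}\big)},\qquad s\ge0 .
\]
\end{thma}

We write $p_j$ for the density of $-\log\CR(\gamma_{2j})$, and $u=\sum_{j\ge1}p_j$.

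For $A\subset\X$, let $\nu(A)$ be the expected number of loops of the full-plane limit which
belong to $A$. This is a version of the $\mathrm{SLE}_6$ loop measure. By Lemma~\ref{lem:nu},
there is a finite measure $\bar\nu$ on $\{\xi\in\X:\CR(\xi)=1\}$ such that $\nu$ is the image of
$dx\times\bar\nu$ under $(x,\xi)\mapsto e^x\xi$, $x\in\R$. Define
\[
\mu(d\gamma\,d\theta)=\mathbf 1_{\gamma\subset\D}\,\nu(d\gamma)\,\frac{d\theta}{2\pi}
\ \text{ on }\X\times[0,2\pi),\qquad
\lambda(da)=\frac{d\log|a|\;d\arg a}{2\pi}\ \text{ on }\C^* .
\]

Given $(\gamma,\theta)$ with $\gamma\subset\D$, set
\begin{equation}\label{eq:g}
g(z)=f_\gamma(e^{i\theta}z),\qquad q=g'(0)=\CR(\gamma)e^{i\theta}.
\end{equation}
We weld the two boundary components of the annulus between $\partial\D$ and $\partial D_\gamma$ by
means of $g$. This matches their harmonic measures seen from $0$, with twist $\theta$. Formally,
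the welded surface is the orbit space $(\D\setminus\{0\})/(z\sim g(z))$.

By Koenigs' theorem~\cite[Section 8]{Mil06}, there is a unique holomorphic $K$ on $\D$ with
\begin{equation}\label{eq:koenigs}
K\circ g=qK,\qquad K(0)=0,\qquad K'(0)=1 .
\end{equation}
It is the limit of $q^{-m}g^{\circ m}$, so it is univalent. It is bounded because $g(\D)$ is
relatively compact in $\D$. The map $K$ identifies the welded surface with the torus $\C^*/q^{\Z}$.
The image of $\gamma$ on this torus is represented by the loop $\xi=K(\gamma)/q$, which satisfies
$f_\xi=K$ and $q\xi\subset D_\xi$. We set
\[
\mathrm{Weld}(\gamma,\theta)=(q,\xi).
\]
This is a bijection onto $\{(q,\xi):\CR(\xi)=1,\ q\xi\subset D_\xi\}$, with inverse
$\gamma=f_\xi^{-1}(q\xi)$, $\theta=\arg q$.

\subsection{Main results}\label{sec:results}

\subsubsection{Wrapping probabilities}

Let $\eta(\tau)=e^{\pi i\tau/12}\prod_{m\ge1}(1-e^{2\pi im\tau})$ be Dedekind's function. For
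$w\in\Lambda$ and $m\ge j\ge1$, put
\[
Z_\tau(w)=\sqrt{\frac{2}{3\im\tau}}\;\frac{1}{|\eta(\tau)|^{2}}
\exp\Big(-\frac{2\pi|w|^2}{3\im\tau}\Big),\qquad
c_{m,j}=(-1)^{m-j}\frac{2m}{m+j}\binom{m+j}{2j}.
\]

\begin{theorem}\label{thm:main}
In the setting of Section~\ref{sec:intro-perc}, for every primitive $\omega\in\Lambda$,
\begin{align}
\lim_{n\to\infty}\P[H_n=\Z\omega]&=\sum_{m\in\Z}\Big(\cos\frac{2\pi m}{3}-(-1)^m\Big)Z_\tau(m\omega),
\label{eq:pinson1}\\
\lim_{n\to\infty}\P[H_n=\Lambda]=\lim_{n\to\infty}\P[H_n=\{0\}]
&=\frac12\sum_{a,b\in\Z}(-1)^{\gcd(a,b)}Z_\tau(a+b\tau),\label{eq:pinson2}
\end{align}
where $\gcd(0,0)=0$. Moreover, for every $j\ge1$,
\begin{equation}\label{eq:number}
\lim_{n\to\infty}\P[J_n(\omega)=j]=\sum_{m\ge j}c_{m,j}\,Z_\tau(m\omega).
\end{equation}
\end{theorem}

Equations~\eqref{eq:pinson1} and~\eqref{eq:pinson2} are Pinson's prediction. For $\tau=i$ and
$\omega=1$ their values are $0.169415\ldots$ and $0.309526\ldots$. So the probability of wrapping
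around a square torus in a prescribed coordinate direction tends to one minus their sum. This is
$0.521058\ldots$, the value used in~\cite{NZ01}. The number of wrapping clusters was studied
numerically in~\cite{PM04}. Formula~\eqref{eq:number} agrees with what the Coulomb gas gives when
non-contractible loops receive their own weight.

\subsubsection{The random torus}

Let $\Pi(q)=\prod_{m\ge1}|1-q^m|^2$.

\begin{theorem}\label{thm:weld}
The image of $\mu$ under $\mathrm{Weld}$ is
\begin{equation}\label{eq:weld}
\Pi(q)\,\mathbf 1_{q\xi\subset D_\xi}\;\bar\nu(d\xi)\,\lambda(dq).
\end{equation}
\end{theorem}

The condition $q\xi\subset D_\xi$ says that $\xi$ is disjoint from its images under $q^{\Z}$.
Thus, given the modulus, the interface follows the loop measure of the torus. The density of the
modulus is $\Pi(q)$ times the total mass of that measure, which is the partition function
\[
\mathcal Z_1(q)=\bar\nu\{\xi:q\xi\subset D_\xi\}.
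\]
This is the form of~\cite[Theorem 1.1]{SY23}, with $\Pi(q)$ in the place of the Liouville factor.

\subsubsection{The Klein bottle}

Let $L_n=n^{-1}(\Z+e^{i\pi/3}\Z)$, and choose $ir_n\in L_n$ with $r_n\to r>0$. Consider critical
percolation on the quotient of $L_n$ by the group generated by $z\mapsto z+1$ and
$z\mapsto-\bar z+ir_n$. Let $2J_n^*$ be the number of interfaces which are homotopic, up to
orientation, to the horizontal circle. These interfaces bound $J_n^*$ black wrapping clusters.

\begin{theorem}\label{thm:klein}
For every $j\ge1$,
\[
\lim_{n\to\infty}\P[J^*_n=j]=\sqrt{\frac2{3r}}\;\frac1{\eta(2ir)}
\sum_{m\ge j}c_{m,j}\,e^{-2\pi m^2/(3r)}.
\]
\end{theorem}

We do not know of an earlier prediction of this formula.

\subsubsection{Overview of the proof and related work}

Percolation is local, so interfaces which stay apart appear independently, and with the same
probabilities on the torus as on the cylinder. This expresses the factorial moments of $J_n(1)$
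through $\nu$. For instance, with $q=e^{2\pi i\tau}$ and $t=2\pi\im\tau$, we get
$\E[J_n(1)]\to t\mathcal Z_1(q)$. On the other hand, \eqref{eq:g} and Theorem~A show that the
modulus $q$ has density $u(t)$ under $\mu$. Theorem~\ref{thm:weld} then gives
$\mathcal Z_1(q)=u(t)/\Pi(q)$. Higher moments are found in the same way.

The proof of Theorem~\ref{thm:weld} resembles a scheme used in~\cite[Section 3]{SY23}: treat the law
of the curves as a conformally covariant measure without normalizing it, change the embedding by a
random conformal map, and compute the Jacobian. There the map is a M\"obius transformation and the
Jacobian is finite dimensional. Here the map is $K$, and we compute the Jacobian on its Taylor
coefficients, where the $m$-th free coefficient contributes $|1-q^m|^2$.

Several ingredients have antecedents elsewhere. The computation of the Jacobian is modelled on the
fixed point formula of Atiyah and Bott~\cite{AB67}. The conformal restriction property of
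percolation loop measures was used by Werner~\cite{Wer08}. The relation between a loop measure and
the chain of nested loops was developed by Kemppainen and Werner~\cite{KW16}. Taylor coefficients
of uniformizing maps serve as coordinates for loop measures in~\cite{CP14,BJ24}.

As a check, let $r\to0$. For $\tau=ir$ and $\omega=1$, the right side of~\eqref{eq:pinson1} decays
like $\exp(-\frac14\cdot\frac{2\pi}r)$, up to a power of $r$. For $j=1$, the limit in
Theorem~\ref{thm:klein} decays like $\exp(-\frac54\cdot\frac\pi{2r})$. These rates are the ones
given by the two-arm exponent $\frac14$ and the four-arm exponent $\frac54$.

\subsection{Future directions}\label{sec:future}

The following questions are not settled here.
\begin{itemize}
\item Arguin~\cite{Arg02} extended Pinson's prediction to the random-cluster model. Its interfaces
are not local, so Section~\ref{sec:moments} does not apply as it stands.
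\item The Klein bottle has a second class of non-contractible interfaces, those which cut it into
two M\"obius strips. Our welding does not produce them.
\item On surfaces of genus at least two, we know of no welding whose moduli have an explicit law.
\item The prediction of~\cite{ZLK99} for the excess number of clusters on a torus requires control
of the contractible loops as well.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{The scaling limit of percolation}

We use the following known facts about critical site percolation on the triangular lattice.

\begin{itemize}
\item[(P1)] The set of oriented interfaces converges in law, for the Hausdorff distance induced by
the uniform spherical distance between loops. This holds in the plane, and in a Jordan domain $D$
with black boundary condition. The limit $\Gamma_D$ in $D$ is conformally invariant~\cite{CN06}.

\item[(P2)] The set of quads in $D$ which have a black crossing converges jointly with the
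interfaces. Call its limit $\mathcal Q_D$. The pair $(\mathcal Q_D,\Gamma_D)$ is conformally
invariant, and each component is a.s.\ a function of the other; see~\cite[Section 2.3]{GPS13}
and~\cite[Theorem 6.10]{HS23}. If a smooth arc cuts $D$ into $D_1$ and $D_2$, then $\mathcal Q_D$
is a.s.\ a function of $(\mathcal Q_{D_1},\mathcal Q_{D_2})$~\cite[Theorem 1.19]{SS11}.

\item[(P3)] By the RSW and BK inequalities, the number of crossings by interfaces of an annulus
with radii $R$ and $2R$ has exponential tails, uniformly in the mesh. Such bounds give tightness
of the interfaces~\cite{AB99}. Fix $R$, let the mesh tend to zero, and then let $r\to0$. The
probability of $k$ alternating arms from radius $r$ to radius $R$ is $r^{(k^2-1)/12+o(1)}$ for
$k=4,6$. The probability of three alternating arms in a half-plane is
$r^{2+o(1)}$~\cite{SW01}.
\end{itemize}

For an open set $D$, write $\nu_D$ for the restriction of $\nu$ to loops contained in $D$.

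\begin{lemma}\label{lem:nu}
The measure $\nu$ has the following properties.
\begin{enumerate}
\item[(i)] If $F:\D\to\C$ is univalent and $F(0)=0$, then $F$ maps $\nu_\D$ to $\nu_{F(\D)}$.
\item[(ii)] The image of $\nu_\D$ under $-\log\CR$ is $u(t)\,dt$.
\item[(iii)] $\nu$ is invariant under multiplication by $\C^*$, and $\nu\{e^{-1}\le\CR\le1\}<\infty$.
Consequently $\bar\nu$ exists, and it is finite and rotation invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
A boundary condition does not affect the interfaces which stay away from the boundary. So for a
Jordan domain $D\ni0$, the measure $\nu_D$ counts the loops of $\Gamma_D$ which belong to $\X$ and
do not touch $\partial D$. By (P1), $F$ maps $\nu_{r\D}$ to $\nu_{F(r\D)}$ for $r<1$. Letting
$r\uparrow1$ gives (i).

With black boundary condition, the loops $\gamma_j$ of Theorem~A have winding number $(-1)^j$.
If $\gamma_2$ comes close to a point of $\partial\D$, then so does $\gamma_1$, and three
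alternating arms start near that point inside a half-plane. The exponent of this event is $2>1$.
A union bound shows that a.s.\ $\gamma_2$ does not touch $\partial\D$, and then neither do the
later loops. Hence $\nu_\D$ is the sum of the laws of $\gamma_2,\gamma_4,\dots$, which is (ii).

Applying (i) to linear maps gives the invariance in (iii). By this invariance and monotone
convergence, $\nu\{e^{-1}\le\CR\le1\}=\lim_{T\to\infty}\int_T^{T+1}u(t)\,dt$. The limit is finite
because $u$ is a renewal density.
\end{proof}

\subsection{Percolation on the cylinder}

We identify the cylinder $\C/\Z$ with $\C^*$ through $z\mapsto e^{2\pi iz}$. Let $L_n$ be as in
Section~\ref{sec:intro-perc} and consider critical percolation on $L_n/\Z$. For $A\subset\X$, let
$\nu_n(A)$ be the expected number of interfaces in $A$. Thus $\nu_n$ gives each simple loop
$\gamma\in\X$ of the hexagonal lattice the mass $2^{-N(\gamma)}$, where $N(\gamma)$ is the number
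of hexagons adjacent to $\gamma$. Since the cylinder is not a domain of the planar lattice, the
convergence of $\nu_n$ needs an argument.

\begin{lemma}\label{lem:cyl}
Let $\varphi:\X\to\R$ be bounded and continuous. Suppose that it vanishes on all loops not
contained in some fixed compact subset of $\C^*$. Then $\int\varphi\,d\nu_n\to\int\varphi\,d\nu$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the family of open rectangles in $\C/\Z$ with rational corners, sides parallel
to the axes, and width less than one. Pass to a subsequence along which $\arg\delta_n$ converges,
and along which the interfaces converge jointly with the quad crossings in all $U\in\mathcal U$.
By Skorokhod's theorem we may assume that the convergence is almost sure. Let $\Gamma$ and
$\mathcal Q_U$ be the limits. Let $\mathcal A_U$ be the set of non-constant oriented subarcs of
loops of $\Gamma$ which are contained in $U$. Regarding $U$ as an annular sector in $\C^*$, define
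the same objects for the full-plane limit. We show that $\Gamma\cap\X$ has the same law in the two
settings.

\emph{Step 1: The local data agree.} In a rectangle $U$, percolation on the cylinder coincides with
planar percolation. By the conformal invariance in (P2), $(\mathcal Q_U,\mathcal A_U)$ has the same
law in the two settings. Moreover, $\mathcal A_U$ can be read from $\Gamma_U$, so it is a function
of $\mathcal Q_U$.

Let $V$ be the cylinder with the line $\operatorname{Re}z=0$ removed. Exhausting $V$ by rectangles,
we see that $(\mathcal Q_U)_{U\subset V}$ has the same law in the two settings. Any other
$U\in\mathcal U$ is cut by the line into two rectangles $U_1,U_2\subset V$. By (P2),
$(\mathcal Q_U,\mathcal A_U)$ is a function of $(\mathcal Q_{U_1},\mathcal Q_{U_2})$. This function
is determined by the law of $(\mathcal Q_U,\mathcal A_U)$, so it is the same in the two settings.
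Hence the whole family $(\mathcal A_U)_{U\in\mathcal U}$ has the same law in both.

\emph{Step 2: No arc is traced twice.} Suppose that two disjoint pieces of discrete interfaces
converge to the same non-constant arc. Then there are $c,R>0$ and a compact set with the following
property. For all small $r$ and all large $n$, at least $c/r$ squares of the $r$-grid in this set
have four alternating arms from radius $2r$ to radius $R$. By (P3), the expected number of such
squares is at most $r^{-3/4+o(1)}$. So this a.s.\ does not happen, in either setting.

Parameterize the limiting loops without intervals of constancy. It follows that each arc in
$\bigcup_U\mathcal A_U$ is traced by only one loop, on only one parameter interval. It also follows
that distinct macroscopic interfaces have distinct limits.

\emph{Step 3: Conclusion.} Suppose that $\gamma\in\X$ is covered by finitely many successively
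overlapping subarcs from $\bigcup_U\mathcal A_U$. By Step 2 applied to the overlaps, these subarcs
follow each other along a single loop of $\Gamma$. Since $\gamma$ has winding number one, it equals
that loop. Conversely, every loop of $\Gamma\cap\X$ has such a cover. So $\Gamma\cap\X$ is the same
function of $(\mathcal A_U)_{U\in\mathcal U}$ in the two settings, and its intensity is $\nu$.

Finally, the sum of $\varphi$ over the discrete interfaces in $\X$ converges a.s.\ to the sum over
$\Gamma\cap\X$. It is uniformly integrable by (P3), because each loop which contributes crosses one
of finitely many fixed annuli. Since the limit does not depend on the subsequence, the lemma
follows.
\end{proof}

\section{Conformal welding and the random torus}\label{sec:weld}

In this section we prove Theorem~\ref{thm:weld}. The proof uses only parts (i) and (iii) of
Lemma~\ref{lem:nu}. We then compute the partition functions needed in Section~\ref{sec:wrap}.

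\subsection{Changing the embedding}

Let $\cS$ be the set of univalent $F:\D\to\C$ with $F(0)=0$ and $F'(0)=1$. It is compact and
metrizable for locally uniform convergence. For $F(z)=z+\sum_{m\ge1}x_mz^{m+1}$, write
\[
\pi_NF=(x_1,\dots,x_N)\in\C^N,\qquad V_N=\pi_N(\cS).
\]
Throughout, $g$, $q$ and $K$ are the functions of $(\gamma,\theta)$ defined in~\eqref{eq:g}
and~\eqref{eq:koenigs}. We first change the embedding by a deterministic map.

\begin{lemma}\label{lem:embed}
Fix $F\in\cS$. The map $(\gamma,\theta)\mapsto(a,\xi)=(q,F(\gamma)/q)$ sends $\mu$ to the
restriction of $\lambda\times\bar\nu$ to $\{a\xi\subset F(\D)\}$. Moreover, $f_\xi=F\circ g/q$.
\end{lemma}

\begin{proof}
Let $\gamma'=F(\gamma)$. Then $f_{\gamma'}=F\circ f_\gamma$, so $q=\CR(\gamma')e^{i\theta}$ and
$f_\xi=F\circ g/q$. By Lemma~\ref{lem:nu}(i), the law of $(\gamma',\theta)$ is
$\nu_{F(\D)}\times d\theta/2\pi$. Since $\bar\nu$ is rotation invariant, the map
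$(\gamma',\theta)\mapsto(a,\gamma'/a)$ with $a=\CR(\gamma')e^{i\theta}$ sends
$\nu\times d\theta/2\pi$ to $\lambda\times\bar\nu$.
\end{proof}

The map $\mathrm{Weld}$ corresponds to the random choice $F=K$, which is the only choice with
$f_\xi=F$. We will impose this equation on $N$ coefficients and then let $N\to\infty$.

\begin{lemma}\label{lem:jets}
Let $N\ge1$.
\begin{enumerate}
\item[(i)] If $F\in\cS$ is bounded, then $\pi_NF$ is an interior point of $V_N$.
\item[(ii)] There is a complex affine map $T_g:\C^N\to\C^N$ with $\pi_N(F\circ g/q)=T_g(\pi_NF)$
for all $F\in\cS$. Its linear part is triangular, with diagonal entries $q,q^2,\dots,q^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $y\in\C^N$, the polynomial $P_y(w)=w+\sum_{m\le N}y_mw^{m+1}$ is univalent on a disk
containing $F(\D)$. Hence $P_y\circ F\in\cS$. The map $y\mapsto\pi_N(P_y\circ F)$ is affine, and
its linear part is triangular with ones on the diagonal. This proves (i). For (ii), write
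$F\circ g/q=g/q+\sum_mx_m\,g^{m+1}/q$ and note that $g(z)^{m+1}/q=q^mz^{m+1}+O(z^{m+2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weld}}

Let $\Theta:\X\times\C^*\to[0,1]$ be continuous. Suppose that, for some $r\in(\frac12,1)$,
$\Theta(\gamma,a)$ vanishes unless $\gamma\subset r\overline\D$ and $1-r\le|a|\le r$. For
$F\in\cS$, define
\[
\Theta_F(a,\xi)=
\begin{cases}\Theta\big(F^{-1}(a\xi),a\big)&\text{if }a\xi\subset F(\D),\\0&\text{otherwise.}\end{cases}
\]
We will show that
\begin{equation}\label{eq:goal}
\iint\Theta_{f_\xi}(a,\xi)\,\lambda(da)\,\bar\nu(d\xi)
=\int\frac{\Theta(\gamma,q)}{\Pi(q)}\,\mu(d\gamma\,d\theta).
\end{equation}
The pair $(\gamma,q)$ determines $\theta$, and these test functions determine measures on
$\{\gamma\subset\D,\ 0<|a|<1\}$. So~\eqref{eq:goal} says that $\mathrm{Weld}^{-1}$ sends
$\mathbf 1_{a\xi\subset D_\xi}\,\lambda\times\bar\nu$ to $\Pi(q)^{-1}\mu$. This is the theorem.

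All integrals below are restricted to $1-r\le|a|\le r$ or to $1-r\le|q|\le r$. On these sets
$\lambda\times\bar\nu$ and $\mu$ are finite, by Lemma~\ref{lem:nu}(iii).

\medskip
\emph{Step 1: Average over embeddings.} The continuous surjection $\pi_N:\cS\to V_N$ between
compact metric spaces has a Borel right inverse $\sigma_N$. Let $\varphi_\e$ be the uniform
probability density on the ball of radius $\e$ around $0$ in $\C^N$. Lemmas~\ref{lem:embed}
and~\ref{lem:jets}(ii), applied with $F=\sigma_N(x)$, give for each $x\in V_N$
\begin{equation}\label{eq:fixedx}
\iint\Theta_{\sigma_N(x)}(a,\xi)\,\varphi_\e(\pi_Nf_\xi-x)\,d\lambda\,d\bar\nu
=\int\Theta(\gamma,q)\,\varphi_\e(T_gx-x)\,d\mu .
\end{equation}
Integrating over $x\in V_N$ with respect to Lebesgue measure, we obtain
\begin{equation}\label{eq:avg}
\iint A_{N,\e}(a,\xi)\,d\lambda\,d\bar\nu=\int\Theta(\gamma,q)\,B_{N,\e}(g)\,d\mu,
\end{equation}
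where
\[
A_{N,\e}(a,\xi)=\int_{V_N}\Theta_{\sigma_N(x)}(a,\xi)\,\varphi_\e(\pi_Nf_\xi-x)\,dx,
\qquad
B_{N,\e}(g)=\int_{V_N}\varphi_\e(T_gx-x)\,dx .
\]

\emph{Step 2: The Jacobian.} By Lemma~\ref{lem:jets}(ii), $x\mapsto T_gx-x$ is an affine bijection
of $\C^N$ with real Jacobian $\Pi_N(q)=\prod_{m\le N}|1-q^m|^2$. Therefore
$B_{N,\e}(g)\le1/\Pi_N(q)$. By~\eqref{eq:koenigs}, this bijection vanishes at $\pi_NK$. That point
is interior to $V_N$, because $K$ is bounded. So $B_{N,\e}(g)=1/\Pi_N(q)$ for all small $\e$,
depending on $g$ and $N$.

The functions $1/\Pi_N$ are uniformly bounded on $\{|q|\le r\}$. Let $\e\to0$ and then
$N\to\infty$. By dominated convergence, the right side of~\eqref{eq:avg} tends to the right side
of~\eqref{eq:goal}.

\medskip
\emph{Step 3: Identify the embedding.} Fix $(a,\xi)$. We first check that
$F\mapsto\Theta_F(a,\xi)$ is continuous on $\cS$. Let $F_m\to F$. If $a\xi\subset F(\D)$, then
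$F_m^{-1}$ is eventually defined on the compact set $a\xi$ and converges uniformly there to
$F^{-1}$. If $a\xi\not\subset F(\D)$, then for large $m$ we have
$F_m(r\overline\D)\subset F(\D)$, and hence $\Theta_{F_m}(a,\xi)=0$. This proves continuity.

The map $f_\xi$ is bounded, so $\pi_Nf_\xi$ is interior to $V_N$. For small $\e$, the quantity
$A_{N,\e}(a,\xi)$ is therefore the average of $\Theta_{\sigma_N(x)}(a,\xi)$ over the ball of radius
$\e$ around $\pi_Nf_\xi$. As $x\to\pi_Nf_\xi$, all limit points of $\sigma_N(x)$ lie in the compact
set $\cS_N=\{F\in\cS:\pi_NF=\pi_Nf_\xi\}$. Thus
\[
\limsup_{\e\to0}\big|A_{N,\e}(a,\xi)-\Theta_{f_\xi}(a,\xi)\big|
\le\max_{F\in\cS_N}\big|\Theta_F(a,\xi)-\Theta_{f_\xi}(a,\xi)\big| .
\]
The compact sets $\cS_N$ decrease to $\{f_\xi\}$, so the right side tends to zero as $N\to\infty$.
Since $0\le A_{N,\e}\le1$, the reverse Fatou lemma in $\e$ and dominated convergence in $N$ show
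that the left side of~\eqref{eq:avg} tends to the left side of~\eqref{eq:goal}. \qed

\subsection{Partition functions of several interfaces}

Write $\gamma\succ\gamma'$ if $\gamma'\subset D_\gamma$. This relation is transitive, and any two
disjoint loops of $\X$ are comparable. For a simply connected domain $D\ni0$ and $\gamma\in\X$, let
$W_1(D,\gamma)=\mathbf 1_{\gamma\subset D}$. For $k\ge2$, let
\[
W_k(D,\gamma)=\nu^{\otimes(k-1)}\{(\gamma_1,\dots,\gamma_{k-1}):
\gamma_1\subset D,\ \gamma_1\succ\dots\succ\gamma_{k-1}\succ\gamma\}.
\]
We define the partition function of $k$ disjoint interfaces on $\C^*/q^{\Z}$ as
\[
\mathcal Z_k(q)=\int W_k(D_\xi,q\xi)\,\bar\nu(d\xi).
\]

\begin{corollary}\label{cor:Zk}
For every $k\ge1$ and almost every $q\in\D$, we have
$\mathcal Z_k(q)=u^{*k}(-\log|q|)/\Pi(q)$.
\end{corollary}

\begin{proof}
We compute the density of $q$ under $W_k(\D,\gamma)\,\mu(d\gamma\,d\theta)$ with respect to
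$\lambda$ in two ways.

By Lemma~\ref{lem:nu}(i) and (ii), the image of $\nu_{D_\gamma}$ under
$\gamma'\mapsto\log\CR(\gamma)-\log\CR(\gamma')$ is $u(t)\,dt$ for each $\gamma\in\X$. Applying
this along the chain of loops, and using~\eqref{eq:g}, we find the density $u^{*k}(-\log|q|)$.

By Lemma~\ref{lem:nu}(i) with $F=K$, we have $W_k(\D,\gamma)=W_k(D_\xi,q\xi)$ when
$(q,\xi)=\mathrm{Weld}(\gamma,\theta)$. So Theorem~\ref{thm:weld} gives the density
$\Pi(q)\mathcal Z_k(q)$.
\end{proof}

\section{Wrapping probabilities via conformal welding}\label{sec:wrap}

In this section we identify $\mathcal Z_k$ with the limiting moments of $J_n=J_n(1)$, and then
prove Theorems~\ref{thm:main} and~\ref{thm:klein}. We put $q=e^{2\pi i\tau}$ and $t=2\pi\im\tau$,
and define $q_n,t_n$ from $\tau_n$ in the same way. Distances and diameters in $\C^*$ refer to the
flat metric of $\C/\Z$.

\subsection{Moments of the number of wrapping clusters}\label{sec:moments}

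Lift the percolation on the torus to a configuration on $\C^*$ which is invariant under
multiplication by $q_n$. Its interfaces in $\X$ are the lifts of the interfaces of class $+1$. If
$J_n\ge1$, they form a sequence $(\gamma_i)_{i\in\Z}$ with
\begin{equation}\label{eq:lift}
\gamma_i\succ\gamma_{i+1},\qquad\gamma_{i+J_n}=q_n\gamma_i .
\end{equation}
Let $E_{n,\e}$ be the event that two of these loops are within distance $2\e$ of each other, or
that one of them has diameter at least $1/(2\e)$. Let $R_n$ be the largest diameter of a path in
$\C$ obtained by lifting one turn of a non-contractible interface of any class. Set $R_n=0$ if
there is no such interface.

\begin{lemma}\label{lem:apriori}
The variables $J_n$ and $R_n$ have exponential tails, uniformly in large $n$. Moreover,
$\limsup_n\P[E_{n,\e}]\to0$ as $\e\to0$. The bounds can be chosen uniformly for $\tau$ in a compact
set.
\end{lemma}

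\begin{proof}
Choose $r_0$ smaller than one tenth of the shortest period of $\Lambda$. Cover the torus by
finitely many disks of radius $r_0/2$. Let $M$ be the total number of crossings by interfaces of
the concentric annuli with radii $r_0/2$ and $r_0$. By (P3), $M$ has exponential tails. Every piece
of interface whose lift travels distance $2r_0$ contains one such crossing. Hence $J_n\le M$ and
$R_n\le4r_0(M+1)$. This proves the first claim and controls the diameters in $E_{n,\e}$.

Between $\gamma_i$ and $\gamma_{i+1}$ there is an interface of winding number $-1$. So if two of
the $\gamma_i$ are within distance $2\e$, then three distinct non-contractible interfaces of the
cylinder meet a disk of radius $2\e$. They create six alternating arms up to radius $r_0$, inside a
disk which projects injectively to the torus. By (P3) and a union bound over an $\e$-grid, this has
probability at most $\e^{-2+35/12+o(1)}$ in the limit $n\to\infty$.
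\end{proof}

\begin{proposition}\label{prop:moments}
For each $k\ge1$, the function $\mathcal Z_k$ is finite and continuous on $\D\setminus\{0\}$, and
\[
\lim_{n\to\infty}\E\binom{J_n}k=\frac tk\,\mathcal Z_k(q).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: A cutoff.} Let
$d(\gamma,\gamma')=\operatorname{dist}(\gamma,\gamma')\mathbf 1_{\gamma\succ\gamma'}$, which is
continuous on $\X^2$. Let $\rho$ be continuous and non-decreasing, with $\rho=0$ on $[0,1]$ and
$\rho=1$ on $[2,\infty)$. For $\vec\gamma=(\gamma^1,\dots,\gamma^k)\in\X^k$, put
$\gamma^{k+1}=q\gamma^1$ and
\[
\chi_\e(\vec\gamma;q)=\rho\Big(\frac1{\e\operatorname{diam}\gamma^1}\Big)
\prod_{i=1}^k\rho\Big(\frac{d(\gamma^i,\gamma^{i+1})}\e\Big).
\]
As $\e\downarrow0$, this increases to the indicator of
$\gamma^1\succ\dots\succ\gamma^k\succ q\gamma^1$.

Let $\ell(\gamma)=\log\max_{z\in\gamma}|z|$, and let $h$ be a continuous, compactly supported
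probability density on $\R$. Define
\[
\mathcal Z_{k,\e}(q)=\int h(\ell(\gamma^1))\,\chi_\e(\vec\gamma;q)\,\nu^{\otimes k}(d\vec\gamma).
\]
Write $\gamma^1=e^x\xi$ with $\CR(\xi)=1$, rescale the other loops by $e^{-x}$, and integrate over
$x$. This shows that $\mathcal Z_{k,\e}$ does not depend on $h$, and that it increases to
$\mathcal Z_k$ as $\e\downarrow0$. The integrand is bounded and jointly continuous in
$(\vec\gamma,q)$. Locally uniformly in $q$, it vanishes unless all $k$ loops lie in a fixed compact
subset of $\C^*$. Hence $\mathcal Z_{k,\e}$ is continuous.

\emph{Step 2: An exact identity on the lattice.} Let $h_n=h*\mathbf 1_{[0,t_n]}$. Then
$\sum_{m\in\Z}h_n(x+mt_n)=1$ for all $x$. By~\eqref{eq:lift},
\[
\sum_{i_1<\dots<i_k<i_1+J_n}h_n(\ell(\gamma_{i_1}))=J_n\binom{J_n-1}{k-1}=k\binom{J_n}k,
\]
where the sum is empty if $J_n=0$. Let $Y_{n,\e}$ be the same sum with the factor
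$\chi_\e(\gamma_{i_1},\dots,\gamma_{i_k};q_n)$ inserted. This factor vanishes for all other choices
of indices. So $Y_{n,\e}$ is a sum over all $k$-tuples of lifted interfaces in $\X$.

Suppose that the mesh is much smaller than $\e$, and let $\vec\gamma$ be a tuple of simple lattice
loops with $\chi_\e(\vec\gamma;q_n)>0$. The loops $q_n^m\gamma^i$, with $m\in\Z$ and $1\le i\le k$,
are nested, and their mutual distances exceed $\e$. So the hexagons adjacent to
$\gamma^1,\dots,\gamma^k$ project to $\sum_iN(\gamma^i)$ distinct hexagons of the torus. The
probability that all the $\gamma^i$ are lifted interfaces is therefore
$\prod_i2^{-N(\gamma^i)}$. This gives
\[
\E[Y_{n,\e}]=\int h_n(\ell(\gamma^1))\,\chi_\e(\vec\gamma;q_n)\,\nu_n^{\otimes k}(d\vec\gamma).
\]
The functions $h_n$ converge uniformly to $t$ times a probability density. By Lemma~\ref{lem:cyl}
and the joint continuity of $\chi_\e$, we get $\E[Y_{n,\e}]\to t\mathcal Z_{k,\e}(q)$.

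\emph{Step 3: Remove the cutoff.} We have
$0\le k\binom{J_n}k-Y_{n,\e}\le k\binom{J_n}k\mathbf 1_{E_{n,\e}}$. By Lemma~\ref{lem:apriori} and
the Cauchy--Schwarz inequality,
\[
t\mathcal Z_{k,\e}(q)\le\liminf_n k\,\E\binom{J_n}k\le\limsup_n k\,\E\binom{J_n}k
\le t\mathcal Z_{k,\e}(q)+o_\e(1),
\]
where the error tends to zero with $\e$, locally uniformly in $\tau$. Letting $\e\to0$ gives the
limit of the moments. Since every $\tau$ has an approximating sequence of lattices, it also shows
that $\mathcal Z_{k,\e}\to\mathcal Z_k$ locally uniformly. So $\mathcal Z_k$ is finite and
continuous.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first make the densities $p_j$ explicit.

\begin{lemma}\label{lem:density}
For $j\ge1$ and $t>0$,
\begin{equation}\label{eq:pj}
\frac tj\,p_j(t)=e^{t/12}\sqrt{\frac{4\pi}{3t}}\sum_{m\ge j}c_{m,j}\,e^{-4\pi^2m^2/(3t)} .
\end{equation}
For $k\ge1$, the series $u^{*k}=\sum_{j\ge k}\binom{j-1}{k-1}p_j$ converges locally uniformly to a
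continuous function.
\end{lemma}

\begin{proof}
Let $s>1/12$ and $b_m=4\pi m/\sqrt3$. By Theorem~A and the binomial series,
\[
\int_0^\infty e^{-st}p_j(t)\,dt
=\sum_{m\ge j}(-1)^{m-j}\binom{m+j-1}{2j-1}e^{-b_m\sqrt{s-1/12}},
\]
and the sum converges absolutely. The function $e^{-b\sqrt{s-1/12}}$ is the Laplace transform of
$b(4\pi t^3)^{-1/2}e^{t/12-b^2/(4t)}$. Since $\frac mj\binom{m+j-1}{2j-1}=|c_{m,j}|$, this
gives~\eqref{eq:pj}.

In particular each $p_j$ is continuous, and $e^{-t}p_1(t)$ is bounded. From $p_j=p_1*p_{j-1}$ we
get $p_j(t)\le Ce^t\,\E[e^{-B}]^{2j-2}$, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: The law of $J_n$.} Both sides of the identity in Corollary~\ref{cor:Zk} are
continuous, so it holds for every $q\in\D\setminus\{0\}$. Since
$\frac1k\binom{j-1}{k-1}=\frac1j\binom jk$, Proposition~\ref{prop:moments} gives, for all $k\ge1$,
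\[
\lim_{n\to\infty}\E\binom{J_n}k=\sum_{j\ge1}\binom jkP_j,
\qquad\text{where}\quad P_j=\frac{t\,p_j(t)}{j\,\Pi(q)}\ge0 .
\]
Let $J$ be a subsequential limit of $J_n$ in law. By Lemma~\ref{lem:apriori}, $J$ has exponential
tails and the moments converge. Hence the finite measures $\sum_jj\,\P[J=j]\,\delta_j$ and
$\sum_jjP_j\,\delta_j$ have the same moments of all orders. The first has an exponential moment, so
they are equal. Thus $\P[J_n=j]\to P_j$ for $j\ge1$. By~\eqref{eq:pj} and
$|\eta(\tau)|^2=e^{-t/12}\Pi(q)$, this is~\eqref{eq:number} for $\omega=1$.

\emph{Step 2: Other classes.} Complete $\omega$ to a basis $(\omega,\omega')$ of $\Lambda$ such
that $\tau'=\omega'/\omega$ has positive imaginary part. Dividing $L_n$ by the period corresponding
to $\omega$ reduces the claim to Step 1 for the modulus $\tau'$. We have
$\im\tau'=\im\tau/|\omega|^2$, and $\sqrt{\im\tau}\,|\eta(\tau)|^2$ is modular invariant. So
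$Z_{\tau'}(m)=Z_\tau(m\omega)$, which proves~\eqref{eq:number}.

The explicit formula for the Chebyshev polynomials reads
\[
\sum_{j=1}^mc_{m,j}(2\cos\alpha)^{2j}=2\cos(2m\alpha)-2(-1)^m .
\]
Take $\alpha=\pi/3$ and sum~\eqref{eq:number} over $j$. This is justified by the tightness of
$J_n(\omega)$ and the Gaussian decay of $Z_\tau(m\omega)$. We obtain~\eqref{eq:pinson1}.

\emph{Step 3: The remaining two events.} By color symmetry, $H_n=\Lambda$ and $H_n=\{0\}$ have the
same probability. Since $R_n$ is tight, we may sum~\eqref{eq:pinson1} over the pairs $\pm\omega$ of
primitive classes. This gives
\[
2\lim_n\P[H_n=\Lambda]
=1-\sum_{a,b\in\Z}\Big(\cos\frac{2\pi\gcd(a,b)}3-(-1)^{\gcd(a,b)}\Big)Z_\tau(a+b\tau).
\]
It remains to check that the cosine terms add up to one. This is a classical consequence of Euler's
pentagonal number theorem, and we recall the computation. Write $q^x=e^{2\pi i\tau x}$. For $s>0$,
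Poisson summation in $a$ gives
\[
G(s):=\sqrt{\frac s{\im\tau}}\sum_{a,b\in\Z}e^{-\pi s|a+b\tau|^2/\im\tau}
=\sum_{a,b\in\Z}q^{(a+sb)^2/(4s)}\;\overline{q^{(a-sb)^2/(4s)}} .
\]
Since $\cos(2\pi d/3)=\frac32\mathbf 1_{3\mid d}-\frac12$, the cosine terms add up to
$(G(6)-G(2/3))/(2|\eta(\tau)|^2)$. For $l\in\Z/12\Z$, let
$\vartheta_l=\sum_{m\equiv l}q^{m^2/24}$. Then
\[
G(6)=\sum_l\vartheta_l\,\overline{\vartheta_l},\qquad
G(2/3)=\sum_l\vartheta_l\,\overline{\vartheta_{5l}} .
\]
We have $\vartheta_{-l}=\vartheta_l$, and $5l\equiv\pm l$ unless $l$ is coprime to $6$. So
$G(6)-G(2/3)=2|\vartheta_1-\vartheta_5|^2$. Euler's theorem says that
$\vartheta_1-\vartheta_5=\eta(\tau)$. This proves~\eqref{eq:pinson2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:klein}}

For $\gamma\in\X$, let $\gamma^*\in\X$ be its complex conjugate traversed backwards. The planar
lattice is symmetric under conjugation, so $\nu$ and $\bar\nu$ are invariant under
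$\gamma\mapsto\gamma^*$. For a holomorphic function $F$, put $F^*(z)=\overline{F(\bar z)}$. Then
$f_{\xi^*}=f_\xi^*$ and $\pi_NF^*=\overline{\pi_NF}$. Define
\[
\mathcal Z_k^*(a)=\int W_k(D_\xi,a\xi^*)\,\bar\nu(d\xi)=\int W_k(D_{\xi^*},a\xi)\,\bar\nu(d\xi).
\]
Rotating $\xi$ shows that $\mathcal Z^*_k(a)$ depends only on $|a|$.

\medskip
\emph{Step 1: The moments.} Let $t=2\pi r$ and $t_n=2\pi r_n$. The Klein bottle is the quotient of
$\C^*$ by $w\mapsto e^{-t_n}\bar w$. So~\eqref{eq:lift} holds with
$\gamma_{i+J_n^*}=e^{-t_n}\gamma_i^*$. Section~\ref{sec:moments} uses only the following properties
of the map $\gamma\mapsto q_n\gamma$. It comes from an isometry of the cylinder which preserves the
lattice, it commutes with dilations by positive reals, and it shifts $\ell$ by $-t_n$. These also
hold for $\gamma\mapsto e^{-t_n}\gamma^*$. Hence $\mathcal Z_k^*$ is continuous and
\[
\lim_{n\to\infty}\E\binom{J_n^*}k=\frac tk\,\mathcal Z_k^*(e^{-t}).
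\]

\emph{Step 2: The welding.} Replace $\varphi_\e(\cdot-x)$ by $\varphi_\e(\cdot-\bar x)$ on both
sides of~\eqref{eq:fixedx}, and repeat the proof of Theorem~\ref{thm:weld}. On the left side $x$
now concentrates at $\pi_Nf_{\xi^*}$.

On the right side we meet the real affine map $x\mapsto T_gx-\bar x$. Its linear part is block
triangular, with diagonal blocks $x_m\mapsto q^mx_m-\bar x_m$. So its Jacobian has absolute value
$\prod_{m\le N}(1-|q|^{2m})$. We must check that its zero is interior to $V_N$.

Let $F$ be the Koenigs function of $g\circ g^*$. It is a bounded element of $\cS$, and
$F\circ g\circ g^*=|q|^2F$. Put $\tilde F=F^*\circ g^*/\bar q$. Since
$F^*\circ g^*\circ g=|q|^2F^*$, we get $\tilde F\circ g\circ g^*=|q|^2\tilde F$. By uniqueness in
Koenigs' theorem, $\tilde F=F$, that is, $F\circ g/q=F^*$. So the zero is $\pi_NF$, which is
interior to $V_N$ by Lemma~\ref{lem:jets}(i). The proof of~\eqref{eq:goal} therefore gives
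\[
\iint\Theta_{f_{\xi^*}}(a,\xi)\,\lambda(da)\,\bar\nu(d\xi)
=\int\frac{\Theta(\gamma,q)}{\prod_{m\ge1}(1-|q|^{2m})}\,\mu(d\gamma\,d\theta).
\]

\emph{Step 3: Conclusion.} The last identity is an equality of measures, so it extends to all
measurable $\Theta\ge0$. Take $\Theta(\gamma,a)=W_k(\D,\gamma)\psi(a)$ with $\psi\ge0$ arbitrary.
As in Corollary~\ref{cor:Zk}, and using continuity, we find
\[
\mathcal Z_k^*(e^{-t})=\frac{u^{*k}(t)}{\prod_{m\ge1}(1-e^{-2mt})}
=\frac{e^{-t/12}\,u^{*k}(t)}{\eta(2ir)} .
\]
The moment argument in Step 1 of the proof of Theorem~\ref{thm:main} now gives
\[
\lim_{n\to\infty}\P[J_n^*=j]=\frac{e^{-t/12}}{\eta(2ir)}\cdot\frac tj\,p_j(t),
\]
and~\eqref{eq:pj} completes the proof. \qed

\begin{thebibliography}{CJSW26}

\bibitem[AB67]{AB67} M.~F. Atiyah and R.~Bott. A Lefschetz fixed point formula for elliptic
complexes: I. \emph{Ann. of Math.} 86, 1967.

\bibitem[AB99]{AB99} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for
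random curves. \emph{Duke Math. J.} 99, 1999.

\bibitem[Arg02]{Arg02} L.-P. Arguin. Homology of Fortuin--Kasteleyn clusters of Potts models on
the torus. \emph{J. Stat. Phys.} 109, 2002.

\bibitem[ARS22]{ARS22} M.~Ang, G.~Remy and X.~Sun. The moduli of annuli in random conformal
geometry. arXiv:2203.12398.

\bibitem[BdT09]{BdT09} C.~Boutillier and B.~de Tili\`ere. Loop statistics in the toroidal
honeycomb dimer model. \emph{Ann. Probab.} 37, 2009.

\bibitem[BJ24]{BJ24} G.~Baverez and A.~Jego. The CFT of SLE loop measures and the
Kontsevich--Suhov conjecture. arXiv preprint, 2024.

\bibitem[Car92]{Car92} J.~Cardy. Critical percolation in finite geometries. \emph{J. Phys. A} 25,
1992.

\bibitem[Car02]{Car02} J.~Cardy. Crossing formulae for critical percolation in an annulus.
\emph{J. Phys. A} 35, 2002.

\bibitem[CJSW26]{CJSW26} G.~Cai, S.~Jin, X.~Sun and B.~Wu. Correlation functions of 2D critical
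models via a KPZ relation for conformal blocks. arXiv:2611.32485.

\bibitem[CN06]{CN06} F.~Camia and C.~M. Newman. Two-dimensional critical percolation: the full
scaling limit. \emph{Comm. Math. Phys.} 268, 2006.

\bibitem[CP14]{CP14} A.~Chavez and D.~Pickrell. Werner's measure on self-avoiding loops and
welding. \emph{SIGMA} 10, 2014.

\bibitem[DSZ87]{DSZ87} P.~Di Francesco, H.~Saleur and J.-B. Zuber. Relations between the Coulomb
gas picture and conformal invariance of two-dimensional critical models. \emph{J. Stat. Phys.} 49,
1987.

\bibitem[Dub15]{Dub15} J.~Dub\'edat. Dimers and families of Cauchy--Riemann operators I.
\emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem[GPS13]{GPS13} C.~Garban, G.~Pete and O.~Schramm. Pivotal, cluster, and interface measures
for critical planar percolation. \emph{J. Amer. Math. Soc.} 26, 2013.

\bibitem[HS23]{HS23} N.~Holden and X.~Sun. Convergence of uniform triangulations under the Cardy
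embedding. \emph{Acta Math.} 230, 2023.

\bibitem[KW16]{KW16} A.~Kemppainen and W.~Werner. The nested simple conformal loop ensembles in
the Riemann sphere. \emph{Probab. Theory Related Fields} 165, 2016.

\bibitem[LPS94]{LPS94} R.~Langlands, P.~Pouliot and Y.~Saint-Aubin. Conformal invariance in
two-dimensional percolation. \emph{Bull. Amer. Math. Soc.} 30, 1994.

\bibitem[Mil06]{Mil06} J.~Milnor. \emph{Dynamics in One Complex Variable}, third edition.
Princeton University Press, 2006.

\bibitem[NZ01]{NZ01} M.~E.~J. Newman and R.~M. Ziff. Fast Monte Carlo algorithm for site or bond
percolation. \emph{Phys. Rev. E} 64, 2001.

\bibitem[Pin94]{Pin94} H.~T. Pinson. Critical percolation on the torus. \emph{J. Stat. Phys.} 75,
1994.

\bibitem[PM04]{PM04} G.~Pruessner and N.~R. Moloney. Winding clusters in percolation on the torus
and the M\"obius strip. \emph{J. Stat. Phys.} 115, 2004.

\bibitem[She09]{She09} S.~Sheffield. Exploration trees and conformal loop ensembles.
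\emph{Duke Math. J.} 147, 2009.

\bibitem[Smi01]{Smi01} S.~Smirnov. Critical percolation in the plane: conformal invariance,
Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.

\bibitem[SS11]{SS11} O.~Schramm and S.~Smirnov. On the scaling limits of planar percolation.
\emph{Ann. Probab.} 39, 2011.

\bibitem[SSW09]{SSW09} O.~Schramm, S.~Sheffield and D.~B. Wilson. Conformal radii for conformal
loop ensembles. \emph{Comm. Math. Phys.} 288, 2009.

\bibitem[SW01]{SW01} S.~Smirnov and W.~Werner. Critical exponents for two-dimensional percolation.
\emph{Math. Res. Lett.} 8, 2001.

\bibitem[SXZ24]{SXZ24} X.~Sun, S.~Xu and Z.~Zhuang. Annulus crossing formulae for critical planar
percolation. arXiv:2410.04767.

\bibitem[SY23]{SY23} X.~Sun and P.~Yu. SLE partition functions via conformal welding of random
surfaces. arXiv:2309.05177.

\bibitem[Wer08]{Wer08} W.~Werner. The conformally invariant measure on self-avoiding loops.
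\emph{J. Amer. Math. Soc.} 21, 2008.

\bibitem[ZLK99]{ZLK99} R.~M. Ziff, C.~D. Lorenz and P.~Kleban. Shape-dependent universality in
percolation. \emph{Physica A} 266, 1999.

\end{thebibliography}
\end{document}
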